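# Critical dissipation makes entropy conditions unnecessary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bounded distributional solution of $\partial_tu+\operatorname{div}f(u)+(-\Delta)^{1/2}u=0$ is the entropy solution. This holds in every dimension, for every $C^{1,\gamma}$ flux and every bounded datum. Consequently, bounded weak solutions of the fractal Burgers equation are unique exactly when the diffusion has order at least one. The same proof shows that every bounded weak solution of the critical surface quasi-geostrophic (SQG) equation is smooth, without assuming any energy inequality. Boundedness is essential: for the critical Burgers equation, every bounded periodic datum has infinitely many weak solutions lying in $C_tL^q_x$ for all $q<\infty$. The main tool is a reverse Hölder inequality for critical Fokker–Planck equations with large measurable drift.

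## 1. Introduction

Let $\Lambda=(-\Delta_x)^{1/2}$ on $\mathbb R^d$. A *bounded weak solution* of

$$\partial_tu+\operatorname{div}f(u)+\Lambda^\lambda u=0,\qquad u(0)=u_0, \tag{1.1}$$

is a function $u\in L^\infty((0,T)\times\mathbb R^d)$ such that

$$\iint\big(u\,\partial_t\varphi+f(u)\cdot\nabla_x\varphi-u\,\Lambda^\lambda\varphi\big)+\int u_0\varphi(0)=0\qquad\text{for all }\varphi\in C_c^\infty([0,T)\times\mathbb R^d).$$

The basic question is how much diffusion is needed for this definition to determine $u$.

### Known results

Alibaud [A] proved existence and uniqueness of *entropy* solutions for all bounded data. For $\lambda>1$, weak solutions are already unique (Droniou, Gallouët and Vovelle [DGV]). For $\lambda<1$, Alibaud and Andreianov [AA] showed that they are not unique for the Burgers flux.

At $\lambda=1$, transport and diffusion have the same order. Global regularity was established in [KNS, DDL, MW, CC, Si]; see [AB] for entropy solutions with general smooth flux. These results concern solutions that have extra regularity or satisfy an energy, entropy or viscosity inequality. For example, Kiselev, Nazarov and Shterenberg [KNS] prove uniqueness among weak solutions in $C_tL^2\cap L_t^{3/(2s)}H^s$, $1/2<s\le1$. To my knowledge, uniqueness among all bounded weak solutions was not known even for the one-dimensional Burgers equation with $u_0=0$.

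The situation for critical SQG is similar. Smooth solutions stay smooth [KNV], and weak solutions satisfying level-set energy inequalities become smooth [CV]. There are also regularity and uniqueness criteria involving a smallness condition [CVi, M]. Buckmaster, Shkoller and Vicol [BSV] constructed non-unique weak solutions of negative regularity. They proposed that rigidity begins at the scaling of $L^\infty$.

### New results

Throughout, $f\in C^{1,\gamma}_{\rm loc}(\mathbb R;\mathbb R^d)$ with $0<\gamma\le1$. No convexity or smallness is assumed.

**Theorem A (uniqueness).** *Let $\lambda=1$ and $u_0\in L^\infty(\mathbb R^d)$. Then (1.1) has exactly one bounded weak solution, namely the entropy solution.*

Together with [DGV, AA], this completes the classification for the fractal Burgers equation with $0<\lambda\le2$: bounded weak solutions are unique for all bounded data **if and only if $\lambda\ge1$**.

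Theorem A follows from a regularity theorem for the larger class of equations

$$\partial_tu+\operatorname{div}\big(f(u)+uv\big)+\Lambda u=0,\qquad v=\mathcal Tu. \tag{1.2}$$

Here $\mathcal T$ is a real, vector-valued Fourier multiplier operator. Its symbol is smooth away from $0$, homogeneous of degree zero and orthogonal to the frequency, so that $\operatorname{div}v=0$. A bounded weak solution of (1.2) is a distributional solution with $u\in L^\infty((0,T)\times\mathbb R^d)$, $v\in L^\infty_{\rm loc}(0,T;L^1_{\rm loc})$, and $v(t)=\mathcal Tu(t)$ in $BMO$ (that is, modulo constants) for a.e. $t$.

**Theorem B (regularity).** *Every bounded weak solution of (1.2) belongs to $L^\infty_{\rm loc}(0,T;C^{1,\gamma'}(\mathbb R^d))$ for all $\gamma'<\gamma$. If $|u|\le M$, then*

$$\|\nabla_xu(t)\|_\infty\le C(d,f,\mathcal T,M)\,t^{-1},\qquad 0<t\le T/2 .$$

*If $f$ is smooth, then $u\in L^\infty_{\rm loc}(0,T;C^k(\mathbb R^d))$ for every $k$.*

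Critical SQG is the case $d=2$, $f=0$, $\mathcal T=\nabla^\perp\Lambda^{-1}$. The critically dissipative porous media equation is also included.

**Corollary.** *Every weak solution $u\in L^\infty((0,T)\times\mathbb T^2)$ of critical SQG is smooth for $0<t<T$. It satisfies the energy equality starting from time $0$.*

**Theorem C (sharpness).** *Let $u_0\in L^\infty(\mathbb T)$ and $T<\infty$. The equation $\partial_tu+\partial_x(u^2/2)+\Lambda u=0$ has infinitely many weak solutions with datum $u_0$ such that*

$$u\in\bigcap_{q<\infty}C([0,T];L^q(\mathbb T)),\qquad \sup_t\int_{\mathbb T}e^{|u|/4}\,dx<\infty .$$

Our main linear estimate has the following further consequence.

**Theorem D (Krylov estimate).** *For every $d$ and $B$ there are $p>1$ and $C$ with the following property. If $|b|\le B$ and a weakly continuous family $(\rho_t)_{t>0}$ of probability measures solves $\partial_t\rho+\operatorname{div}(b\rho)+\Lambda\rho=0$, then $\|\rho\|_{L^p((0,1)\times\mathbb R^d)}\le C$.*

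In particular, $\mathbb E\int_0^1g(t,X_t)\,dt\le C\|g\|_{L^{p'}}$ when $X$ is a Cauchy process with an arbitrary bounded measurable drift. For stable noise of index greater than one, see [K]. The second-order analogue of our reverse Hölder inequality is due to Fabes and Stroock [FS]. Related absolute continuity and equi-integrability theorems for local operators appear in [DR, GR].

We do not treat merely Lipschitz fluxes, and we do not claim uniqueness for SQG with rough data.

### Method

The chain rule is unavailable for weak solutions, so one cannot truncate and run a De Giorgi argument. Instead we propagate regularity downward through the *values* of $u$.

Suppose $u$ is Hölder continuous above a level $k$. For $a$ slightly larger than $k$, the function $\rho=a-u$ is then locally positive near points where $u\approx k$. It solves a linear equation with rough drift. The reverse Hölder inequality prevents $\rho$ from concentrating, so the equation is almost linear where $\rho$ is small on average. This gives small oscillation in a band of values below $k$. A John–Nirenberg argument improves small oscillation to Hölder continuity. The band has a fixed width, so finitely many steps cover the range of $u$.

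### Notation

Let $P_y(x)=c_dy(y^2+|x|^2)^{-(d+1)/2}$ be the Poisson kernel, and write $P_yh=P_y*h$. Set

$$d\mu=P_1(x)\,dx,\qquad \square_R=(-R,R)\times B_R .$$

The operators $\nabla$ and $\Delta$ act in $(x,y)$, while $\operatorname{div}$ acts in $x$ only. We use

$$|\nabla^jP_y|\le C_jy^{-j}P_y,\qquad |\nabla_x^jP_y(x)|\le C_j\,y\,(y+|x|)^{-d-1-j}. \tag{1.3}$$

If $\partial_t\rho+\operatorname{div}m+\Lambda\rho=0$ with $\rho,m\in L^\infty_tL^1(\mu)$, then

$$(\partial_t-\partial_y)P_y\rho+\operatorname{div}P_ym=0,\qquad y>0. \tag{1.4}$$

To see this, test with cutoffs of $P_y(x-\cdot)$. These cutoffs, their gradients and their half-Laplacians are dominated by a fixed multiple of $P_1$. In particular, $P_y\rho$ and its $(x,y)$-derivatives have locally Lipschitz representatives in $\{y>0\}$, which we always use.

## 2. A reverse Hölder inequality

**Proposition 1.** *Let $\partial_t\rho+\operatorname{div}(\rho b)+\Lambda\rho=0$ on $(-2,2)\times\mathbb R^d$, with $|\rho|(1+|b|^2)\in L^\infty_tL^1(\mu)$. Assume that $Z=P_y\rho$ is positive on $D=\square_2\times(0,2)$. Assume also that, for a.e. $t$ and every $(x,y)\in B_2\times(0,2)$, there is $c\in\mathbb R^d$ with*

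$$|c|\le B(1+|\log y|),\qquad P_y\big(|\rho|(1+|b-c|^2)\big)(t,x)\le B\,Z(t,x,y). \tag{2.1}$$

*Then there are $p\in(1,1+\frac1{2d}]$ and $C$, depending only on $d$ and $B$, such that*

$$\|\rho\|_{L^p(\square_1)}\le C\,Z(0,0,1).$$

*Proof.* Normalize $Z(0,0,1)=1$. Write $p=1+\tau$ with $0<\tau\le1/(2d)$. The constants below do not depend on $\tau$. Define

$$g=\nabla\log Z,\qquad \beta=\frac{P_y(\rho b)}Z,\qquad \nu=\frac{P_y(\rho|b|^2)}Z-|\beta|^2 .$$

Subtracting a constant from $b$ changes neither $\nabla\beta$ nor $\nu$. Hence (1.3), (1.4) and (2.1) give

$$y|g|+y|\nabla\beta|+|\nu|\le C_0,\qquad |\beta|+y|\partial_t\log Z|\le C(1+|\log y|), \tag{2.2}$$

where $C_0=C_0(d,B)\ge1$.

It follows that $Z(t,0,1)\le C$, and so $\int|\rho(t)|\,d\mu\le C$. Therefore $Z\le Cy^{-d}$ and $\int_{B_2}Z\,dx\le C$ in $D$. Since $d\tau\le1/2$,

$$\int_DZ^p(1+|\log y|)\le C. \tag{2.3}$$

Choose a smooth $\chi\ge0$, compactly supported in $\square_2\times[0,2)$ and equal to $1$ on $\square_1\times[0,1]$. For $0<h<1$ put $\eta=(y-h)_+$, and consider the finite quantities

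$$I=\int_D\chi\eta Z^p|g|^2,\qquad J=\int_D\chi\eta Z^p|\nabla\beta|^2,\qquad S=\int_{\{y=h\}}\chi Z^p .$$

Green's formula gives, for $F$ smooth in $(x,y)$,

$$\Big|\int_D\chi\eta\,\Delta F-\int_{\{y=h\}}\chi F\Big|\le C\int_D|F|. \tag{2.4}$$

*First inequality.* Since $Z$ is harmonic, $\Delta Z^p=p\tau Z^p|g|^2$. By (2.3) and (2.4),

$$S\le2\tau I+C. \tag{2.5}$$

*Second inequality.* The operator $\Delta+2g\cdot\nabla$ annihilates the quotient of any harmonic function by $Z$. Thus $\Delta\nu+2g\cdot\nabla\nu=-2|\nabla\beta|^2$. A direct computation now gives

$$\Delta(Z^pe^{-\nu})=Z^pe^{-\nu}\big(2|\nabla\beta|^2+|\nabla\nu-\tau g|^2+\tau|g|^2\big).$$

Since $\nu$ is bounded, (2.4) yields

$$J\le CS+C. \tag{2.6}$$

*Third inequality.* Let $\mathcal D=\partial_t-\partial_y+\beta\cdot\nabla_x$. Equation (1.4) says that $\mathcal D\log Z=-\operatorname{div}\beta$. Differentiating,

$$\mathcal Dg=-\nabla\operatorname{div}\beta-\sum_{i=1}^dg_i\nabla\beta_i .$$

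Apply the identity $\int_D(\mathcal DF+F\operatorname{div}\beta)=0$ to $F=\frac12\chi\eta^2Z^p|g|^2$. The derivative of $\eta^2$ contributes $-I$, so

$$I=\frac12\int\eta^2Z^p|g|^2\mathcal D\chi-\int\chi\eta^2Z^p\Big(\frac\tau2|g|^2\operatorname{div}\beta+\sum_{i=1}^dg_i\,g\cdot\nabla\beta_i+g\cdot\nabla\operatorname{div}\beta\Big).$$

Integrate the last term by parts in $(x,y)$, using $\nabla\cdot(Z^pg)=\tau Z^p|g|^2$:

$$-\int\chi\eta^2Z^pg\cdot\nabla\operatorname{div}\beta=\int Z^p\operatorname{div}\beta\,\big(2\chi\eta\,g_y+\tau\chi\eta^2|g|^2+\eta^2g\cdot\nabla\chi\big).$$

The terms containing a derivative of $\chi$ are bounded, by (2.2) and (2.3). Since $\eta|g|\le C_0$, every other integrand is at most $C\chi\eta Z^p|g||\nabla\beta|$. Thus $I\le C\sqrt{IJ}+C$, and

$$I\le CJ+C. \tag{2.7}$$

Together, (2.5)–(2.7) give $S\le C\tau S+C$. Fix $\tau$ with $C\tau\le1/2$, let $h\to0$, and apply Fatou's lemma. ∎

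*Proof of Theorem D.* For $h>0$, the positive function $P_h\rho$ solves the same equation with drift $P_h(b\rho)/P_h\rho$, which is bounded by $B$. Rescaling Proposition 1, with $c=0$, gives

$$\int_{2r}^{4r}\!\int_{B_r(x)}(P_h\rho)^p\le Cr^{d+1}\big(P_{r+h}\rho_{3r}(x)\big)^p .$$

Integrating in $x$, we get $\int_{2r}^{4r}\int(P_h\rho)^p\le Cr^{1-d(p-1)}$. Sum over dyadic $r\le1/4$ and let $h\to0$. ∎

## 3. Moving frames and the excess

In Sections 3–5, $u$ is a bounded weak solution of (1.2) with $|u|\le M$. Constants may depend on $d,f,\mathcal T,M$. We write $U=P_yu$ and $V=P_yv$. The letter $a$ denotes a constant with $|a|\le M+1$.

**Lemma 2.** *For $1<q<\infty$ and bounded $h$,*

$$\Big\|\mathcal Th-\int\mathcal Th\,d\mu\Big\|_{L^q(\mu)}\le C_q\|h\|_{L^q(\mu)} .$$

*Proof.* Let $\mathcal K$ be the kernel of $\mathcal T$. Use the representative

$$\mathcal T(h1_{B_2})(x)+\int_{|x'|>2}\big(\mathcal K(x-x')-\mathcal K(-x')\big)h(x')\,dx'.$$

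For $i\ge0$, let $h_i$ be the $L^q$ average of $h$ on $B_{2^i}$. Then $\|h\|_{L^q(\mu)}^q\approx\sum_i2^{-i}h_i^q$.

The $L^q$ boundedness of $\mathcal T$ and the kernel estimates bound the $L^q$ average of this representative on $B_{2^j}$ by $C\sum_i\min(1,2^{j-i})h_i$. The sequence $2^{-n/q}\min(1,2^n)$ is summable over $\mathbb Z$, so Young's inequality bounds the representative in $L^q(\mu)$. Subtracting the mean costs at most a factor $2$. ∎

Since $\mathcal T$ maps constants to constants, rescaling gives, with $c=V(t,x,y)$,

$$P_y(|v-c|^q)(t,x)\le C_q\,P_y(|u-a|^q)(t,x),\qquad |\nabla V|\le C/y. \tag{3.1}$$

Following [CV], we move with the averaged velocity. Given $z=(t_0,x_0)$ and $r>0$, solve $\dot X=V(t,X,r)$ with $X(t_0)=x_0$. Define

$$u^{z,r}(s,x)=u\big(t_0+rs,\;X(t_0+rs)+rx\big),$$

$$Q(z,r)=\{(t,x):|t-t_0|<r,\ |x-X(t)|<r\}.$$

We call these coordinates the *chart of $(z,r)$*. The change of variables has Jacobian $r^{d+1}$ and turns $Q(z,r)$ into $\square_1$. With $v$ replaced by $v-\dot X$, the function $u^{z,r}$ again solves (1.2). It is *centered*, meaning that $V(s,0,1)=0$ for a.e. $s$. When $v=0$, charts are ordinary rescalings.

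A centered solution satisfies $|V(s,x,y)|\le C\big(|\log y|+\log(2+|x|/y)\big)$, by (3.1). Gronwall's inequality then gives two geometric facts.

* **(G1)** The trajectory at scale $y$ through the origin obeys $|X(s)|\le C|s|(1+|\log y|)$ for $|s|\le4y$. In particular, $\square_R\subset Q(0,R^2)$ for large $R$.
* **(G2)** If $r\le2\le R$ and $Q(z,r)$ meets $\square_R$, then $\operatorname{diam}Q(z,r)\le C\log R$.

Let $\|\cdot\|_q$ be the $L^q$ norm for the probability measure $\frac18\,ds\,d\mu$ on $(-4,4)\times\mathbb R^d$. Define the *excess*

$$E(z,r)=\|u^{z,r}-U(z,r)\|_1 .$$

The definitions of $U$, $Q$ and $E$ are compatible with changes of chart. For a centered solution, (3.1) gives

$$\|v\|_q^q\le C_q\|u-a\|_1\quad(1<q<\infty),\qquad \|(u-a)v\|_1\le C\|u-a\|_1. \tag{3.2}$$

**Lemma 3.** *For a centered solution and any $L$,*

$$|U-a|+|\nabla U|\le C_L\|u-a\|_1\quad\text{on }(-4,4)\times B_L\times[\tfrac12,2].$$

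*Proof.* Apply (1.4) to $u-a$, whose flux is $m=f(u)-f(a)+(u-a)v$. By (3.2), $\|m\|_1\le C\|u-a\|_1$. For fixed $(x,y)$ in the stated range, the $W^{1,1}(-4,4)$ norms of $U-a$ and $\nabla U$ are therefore at most $C_L\|u-a\|_1$. Now use $W^{1,1}\subset L^\infty$. ∎

Applying the lemma in charts, and using (G2), we obtain

$$E(z,r)+|U(z,r)-a|\le C\|u^{z,r}-a\|_1, \tag{3.3}$$

$$r|\nabla U(z,r)|\le CE(z,r), \tag{3.4}$$

$$|U(z',r)-U(z,r)|\le C\min\{E(z,r),E(z',r)\}\qquad\text{for }z'\in Q(z,r). \tag{3.5}$$

## 4. Two estimates for the excess

The first estimate says that any integrability above $L^1$ makes the equation almost linear.

**Lemma 4.** *Fix $p\in(1,2]$ and $N>0$. There is $\sigma=\sigma(p,\gamma)\in(0,1)$ with the following property. Let $u$ be centered, let $\theta>0$ be small, and put $L=1/\theta$ and $w=u-a$. Suppose that*

$$\|w\|_{L^2(-4,4;L^1(\mu))}\le A,\qquad \|w\|_{L^p((-4,4)\times B_L)}\le L^NA. \tag{4.1}$$

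*Then, with $\bar u=U(-1,-f'(a),1)$,*

$$\|u^{0,\theta}-\bar u\|_1\le CA\big(\theta^{1/2}+\theta^{-N-2d-2}A^\sigma\big). \tag{4.2}$$

*Proof.* Put $c=f'(a)$ and $G=f(u)-f(a)-cw+wv$. Then

$$\partial_sw+c\cdot\nabla_xw+\Lambda w=-\operatorname{div}G,\qquad |G|\le C|w|(|w|^\gamma+|v|).$$

Choose $m>1/\gamma$ so large that $1/q:=1/p+1/m<1$, and let $\sigma=1/m$. By (3.2), (4.1) and Hölder's inequality,

$$\|G\|_1\le CA,\qquad \|G\|_{L^q((-4,4)\times B_L)}\le CL^NA\,(L^{d+1}A)^\sigma .$$

Use Duhamel's formula from time $-1$; it follows by integrating (1.4) along straight lines and letting $y\to0$. It gives $w=h+w_1+w_2$, where

$$h(s,x)=U\big(-1,\,x-c(s+1),\,s+1\big)-a ,$$

and $w_1,w_2$ are the contributions of $G1_{B_L}$ and $G1_{B_L^c}$. We estimate the three terms on $\Omega=(-\frac12,\frac12)\times B_1$.

By Lemma 3, $|h|+|\nabla_{s,x}h|\le CA$ on $\Omega$. Also $h(0,0)=\bar u-a$.

The kernel $1_{s>0}\nabla_xP_s(x)$ is homogeneous of degree $-d-1$, odd in $x$, and locally Lipschitz away from the origin. It is therefore a Calderón–Zygmund kernel on $\mathbb R^{1+d}$ [St, Ch. II]. After the shear $x\mapsto x-cs$, this gives

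$$\|w_1\|_{L^q(\Omega)}\le CL^{N+d+1}A^{1+\sigma}.$$

By (1.3), on $\Omega$,

$$|w_2|\le C\int_{-1}^1\!\int_{|x|>L}|G|\,|x|^{-d-2}\le C\theta A .$$

Let $X$ be the trajectory at scale $\theta$ through the origin. By (G1), $|X(s)|\le C\theta|\log\theta|$ for $|s|\le4\theta$. The left side of (4.2) equals

$$\frac1{8\theta}\int_{-4\theta}^{4\theta}\!\int|w-h(0,0)|\,P_\theta(x-X(s))\,dx\,ds .$$

For $|x|>1$ we have $P_\theta(x-X)\le C\theta P_1(x)$. By (4.1) and Cauchy–Schwarz in time, this region contributes at most $C\theta^{1/2}A$. For $|x|\le1$, the terms $h-h(0,0)$, $w_2$ and $w_1$ contribute at most $CA\theta|\log\theta|$, $C\theta A$ and $C\theta^{-d-1}\|w_1\|_{L^q(\Omega)}$ respectively. Adding these bounds proves (4.2). ∎

The second estimate is of John–Nirenberg type. It needs control of the excess only in a narrow band of values.

**Lemma 5.** *Let $\varepsilon>0$ be small and $\ell=\log(1/\varepsilon)$. Let $u$ be a centered solution on $|s|<6\varepsilon^{-4}$, and put $a=U(0,0,1)$. Suppose that $E(s,x,y)\le\varepsilon$ whenever*

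$$|s|\le\varepsilon^{-4},\qquad y\le\varepsilon^{-4},\qquad |U(s,x,y)-a|\le\varepsilon\ell^2 .$$

*Then $\|u-a\|_2\le C\varepsilon\ell$.*

*Proof.* Let $R=\varepsilon^{-2}$ and $z\in\square_R$. Move from $(0,1)$ up to $(0,R^2)$, across to $(z,R^2)$, and down to $(z,1)$. By (3.4), (3.5) and (G1), $U$ changes by at most $C_1\varepsilon\ell$ as long as it stays in the band. Since $C_1\ell<\ell^2$, it never leaves the band. Thus

$$|U(z,1)-a|\le C_1\varepsilon\ell\qquad\text{on }\square_R .$$

Let $K$ be a large constant and $n=\lceil(4d+8)\ell\rceil$. For $0\le j\le n$ define

$$a_j=a+C_1\varepsilon\ell+2jK\varepsilon,\qquad S_j=\{z\in\square_{R-j\sqrt R}:\ U(z,y)>a_j\text{ for some }y\le1\}.$$

All these levels lie in the band when $\varepsilon$ is small. We claim that $|S_{j+1}|\le\frac12|S_j|$.

Put $a'=a_j+K\varepsilon$. For $z\in S_{j+1}$, let $r(z)$ be the largest $y\le1$ with $U(z,y)=a'$. Then $E(z,r(z))\le\varepsilon$, and $U(z,y)>a'+K\varepsilon$ for some $y<r(z)$. For large $K$, (3.5) and (G2) give $Q(z,r(z))\subset S_j$.

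The Vitali selection procedure gives disjoint cylinders $Q_i=Q(z_i,r_i)$ from this family, such that every $Q(z,r(z))$ meets some $Q_i$ with $r(z)\le2r_i$. In the chart of $(z_i,r_i)$, such a point $z$ has coordinates $|s|<3$ and $|x|\le C$, by (G2). Moreover,

$$\sup_{y\le2}P_y\big|u^{z_i,r_i}(s)-a'\big|(x)>K\varepsilon .$$

For bounded $x$, this maximal function is controlled by a local Hardy–Littlewood maximal function plus the $L^1(\mu)$ norm. The weak $(1,1)$ inequality on each time slice shows that such points $(s,x)$ have measure at most $CE(z_i,r_i)/(K\varepsilon)\le C/K$. Hence

$$|S_{j+1}|\le\frac CK\sum_i|Q_i|\le\frac CK|S_j| ,$$

which proves the claim for large $K$.

It follows that $|S_n|\le CR^{d+1}2^{-n}\le C\varepsilon^2$. Since $U\to u$ a.e. as $y\to0$, we have $u\le a+C\varepsilon\ell$ a.e. on $\square_{R/2}\setminus S_n$. The lower bound is symmetric. Finally, $\mu(B_{R/2}^c)\le C\varepsilon^2$. Since $u$ is bounded, the exceptional sets contribute at most $C\varepsilon$ to $\|u-a\|_2$. ∎

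## 5. Proof of Theorem B

### Choice of constants

The function $\rho=a-u$ solves

$$\partial_t\rho+\operatorname{div}(\rho b)+\Lambda\rho=0,\qquad b=v+\int_0^1f'(u+\xi\rho)\,d\xi .$$

Here we used $\operatorname{div}v=0$. Since $\rho$ is bounded, (3.1) gives, with $c=V(t,x,y)$,

$$P_y\big(|\rho|(1+|b-c|^2)\big)\le CP_y|\rho|+CP_y(\rho^2)\le CP_y|\rho| .$$

Consequently there is a fixed $B$ such that, in any chart,

$$\text{(2.1) holds wherever }|x|<2,\ y<2\text{ and }P_y|\rho|\le2P_y\rho. \tag{5.1}$$

Let $p$ and $C_0$ be given by Proposition 1 and (2.2) for this $B$. Let $\sigma$ be given by Lemma 4. Define

$$N=2C_0+2d+2,\qquad \kappa=\frac{\sigma}{N+2d+3+C_0},\qquad \frac1\alpha=5\sum_{j\ge0}(1+\kappa/4)^{-j}.$$

With this choice of $\kappa$,

$$\text{if }A\le C\theta^{1/\kappa-C_0},\text{ then the right side of (4.2) is at most }C'A\theta^{1/2}. \tag{5.2}$$

For $k\in\mathbb R$, consider the following statement.

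> $\mathcal P(k)$: For every compact interval $J\subset(0,T)$ there are $C_J,r_J>0$ such that $E(z,r)\le C_Jr^\alpha$ whenever $z\in J\times\mathbb R^d$, $r\le r_J$ and $U(z,r)\ge k$.

It is vacuous for $k>M$. We shall find a small $\delta>0$, depending only on $d,f,\mathcal T,M$, such that

$$\mathcal P(k)\Longrightarrow\mathcal P(k-\delta)\qquad\text{for }-M\le k\le M+\delta. \tag{5.3}$$

Assume $\mathcal P(k)$.

### Step 1: small excess in a band

*Claim. For every compact interval $J_0\subset(0,T)$ there is $r_0>0$ such that*

$$E(z,r)\le\delta^{1+\kappa/4}\quad\text{if }z\in J_0\times\mathbb R^d,\ \ r\le r_0,\ \ U(z,r)\in[k-2\delta,k+\delta]. \tag{5.4}$$

Apply $\mathcal P(k)$ on a slightly larger interval. By (3.4) and (3.5), for small $\bar r$,

$$(U(z',r')-k)_+\le(U(z,r)-k)_++C_{J_0}\bar r^{\,\alpha}\qquad\text{if }z'\in Q(z,\bar r)\text{ and }r,r'\le\bar r .$$

Put $\theta=\delta^\kappa$, $R=\delta^{-2}$, $a=k+3\delta$, $\rho=a-u$ and $Z=a-U$. Let $(z,r)$ be as in (5.4), and let $r'\to0$ in the last inequality. If $r_0$ is small, we get $u\le k+2\delta$ a.e. on $Q(z,\bar r)$ for every $\bar r\in[r,R^2\theta^{-3}r]$.

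Take any $r'\in[r,\theta^{-3}r]$. By (G1), $\rho\ge\delta$ on $\square_R$ in the chart of $(z,r')$. For $|x|<R/2$ and $y<2$, the measure $P_y(x-\cdot)$ gives mass at most $C\delta^2$ to $B_R^c$. So for small $\delta$, in each of these charts,

$$Z\ge\delta/2,\qquad P_y|\rho|\le2Z\qquad\text{on }(-4,4)\times B_{R/2}\times(0,2). \tag{5.5}$$

By (5.1), both Proposition 1 and the pointwise bounds (2.2) apply in these charts.

Set $A_0=Z(z,r/\theta)$. We have $Z(z,r)\le5\delta$, and $|y\,\partial_y\log Z(z,y)|\le C_0$ for $r\le y\le\theta^{-3}r$. Hence

$$A_0\le5\delta\theta^{-C_0},\qquad Z(z,r/\theta^3)\le\theta^{-2C_0}A_0 .$$

Work in the chart of $(z,r/\theta)$, and put $L=1/\theta$. By (2.2) and (5.5), the quantities $Z(s,0,1)$, $Z(s,-f'(a),1)$ and $\int|\rho(s)|\,d\mu$ are all comparable to $A_0$ for $|s|<4$. Proposition 1, applied in the chart of $(z,r/\theta^3)$, together with (G1), gives

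$$\|\rho\|_{L^p(\square_L)}\le\|\rho\|_{L^p(Q(0,L^2))}\le CL^{2d+2}L^{2C_0}A_0=CL^NA_0 .$$

Thus (4.1) holds with $A=CA_0\le C\theta^{1/\kappa-C_0}$. Lemma 4, (5.2) and (3.3) yield

$$E(z,r)+|U(z,r)-\bar u|\le C\theta^{1/2}A_0 .$$

But $a-\bar u=Z(-1,-f'(a),1)\ge A_0/C$. For small $\delta$ it follows that

$$5\delta\ge a-U(z,r)\ge A_0/(2C).$$

Therefore $E(z,r)\le C\delta^{1+\kappa/2}\le\delta^{1+\kappa/4}$, which proves (5.4).

### Step 2: the excess in the band improves

Starting from $\varepsilon_0=\delta^{1+\kappa/4}$, define

$$\varepsilon_{n+1}=\varepsilon_n^{1+\kappa/4},\qquad \ell_n=\log(1/\varepsilon_n),\qquad r_{n+1}=\varepsilon_n^5r_n .$$

Let $I_0=[k-2\delta,k+\delta]$. Obtain $I_{n+1}$ by removing length $2\varepsilon_n\ell_n^2$ from each end of $I_n$. Obtain $J_{n+1}$ by removing length $r_n$ from each end of $J_n$.

For small $\delta$ we have $\sum2\varepsilon_n\ell_n^2\le\delta$, so every $I_n$ contains $[k-\delta,k]$. Given a compact interval $J\subset(0,T)$, take $J_0$ slightly larger and $r_0$ small, so that every $J_n$ contains $J$.

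We prove by induction that

$$E(z,r)\le\varepsilon_n\quad\text{if }z\in J_n\times\mathbb R^d,\ \ r\le r_n,\ \ U(z,r)\in I_n. \tag{5.6}$$

The case $n=0$ is (5.4). Assume (5.6), and let $(z,r)$ satisfy the conditions with index $n+1$. Put $\theta=\varepsilon_n^\kappa$ and $a=U(z,r/\theta)$. By (3.4) and continuity in the scale,

$$|a-U(z,r)|\le C\varepsilon_n\ell_n\le\varepsilon_n\ell_n^2 .$$

Thus $[a-\varepsilon_n\ell_n^2,\,a+\varepsilon_n\ell_n^2]\subset I_n$. Also $\varepsilon_n^{-4}r/\theta\le r_n$. So Lemma 5 applies in the chart of $(z,r/\theta)$ and gives

$$\|u^{z,r/\theta}-a\|_2\le C\varepsilon_n\ell_n .$$

This implies (4.1) with $A=C\varepsilon_n\ell_n\le\theta^{1/\kappa-C_0}$. Lemma 4, (5.2) and (3.3) then give

$$E(z,r)\le C\ell_n\varepsilon_n^{1+\kappa/2}\le\varepsilon_{n+1},$$

which completes the induction.

By the definition of $\alpha$, we have $r_{n+1}=r_0\prod_{j\le n}\varepsilon_j^5\ge r_0\varepsilon_n^{1/\alpha}$. Let $z\in J\times\mathbb R^d$, $r_{n+1}<r\le r_n$ and $U(z,r)\in[k-\delta,k]$. Then

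$$E(z,r)\le\varepsilon_n\le(r/r_0)^\alpha .$$

Together with $\mathcal P(k)$, this proves (5.3).

After finitely many steps we reach $\mathcal P(-M)$. By (3.4), $|\nabla U|\le C_Jy^{\alpha-1}$ for small $y$. Hence $u\in L^\infty_{\rm loc}(0,T;C^\alpha(\mathbb R^d))$. The bound on each interval $J$ depends only on $d,f,\mathcal T,M,J,T$.

### Step 3: higher regularity

This step is a variant of the bootstrap of Constantin and Wu [CW]. Suppose that $u\in L^\infty_{\rm loc}C^\omega$ for some $\omega\in(0,1)$. Then $v\in L^\infty_{\rm loc}\dot C^\omega$. Put $\omega'=(1+\gamma)\omega<2$.

At a point $(t,x,y)$, freeze $a=U$ and $c=V$, and set

$$G=f(u)-f(a)-f'(a)(u-a)+(u-a)(v-c).$$

Then

$$\operatorname{div}(f(u)+uv)=(f'(a)+c)\cdot\nabla_xu+\operatorname{div}G,\qquad |G(t,x')|\le C(y+|x-x'|)^{\omega'}.$$

By (1.3) and (1.4),

$$\big|\big(\partial_t-\partial_y+(f'(U)+V)\cdot\nabla_x\big)\nabla_x^2U\big|\le Cy^{\omega'-3}.$$

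Integrate backward along the characteristics of this operator for a fixed short time $t_1$. Along them $y$ increases at unit speed, and at the far endpoint $|\nabla_x^2U|\le Ct_1^{-2}$. Thus $|\nabla_x^2U|\le Cy^{\omega'-2}$ on compact time intervals. Since $\partial_y^2U=-\Delta_xU$, the function $u(t)$ is bounded in the Hölder–Zygmund space of order $\omega'$ [St, Ch. V, §4].

Repeating this argument gives $u\in L^\infty_{\rm loc}C^{1,\gamma'}$ for every $\gamma'<\gamma$. All constants are uniform over solutions with $|u|\le M$, so scaling gives the bound $C/t$.

Finally, let $f$ be smooth and $u\in L^\infty_{\rm loc}C^{k,\omega}$ with $k\ge1$. Any spatial derivative $w$ of $u$ of order $k$ satisfies

$$\partial_tw+b\cdot\nabla_xw+\Lambda w\in L^\infty_{\rm loc}C^\omega,\qquad b=f'(u)+v,\qquad \nabla_xb\in L^\infty_{\rm loc}C^\omega .$$

With frozen values $b_0=P_yb(t,x)$ and $w_0=P_yw(t,x)$, write

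$$(b-b_0)\cdot\nabla_xw=\operatorname{div}\big((b-b_0)(w-w_0)\big)-(w-w_0)\operatorname{div}b .$$

The preceding argument then applies to $w$ with $\omega'=1+\omega$, and gives $u\in L^\infty_{\rm loc}C^{k+1,\omega}$. Theorem B follows. ∎

## 6. Proofs of Theorem A and the Corollary

*Proof of Theorem A.* The entropy solution of [A] is a bounded weak solution, so only uniqueness needs proof. We first show that any bounded weak solution attains its datum strongly.

By Theorem B and the equation, $u$ is Lipschitz in $(t,x)$ on compact time intervals in $(0,T)$. Let $\phi\in C_c^\infty(\mathbb R^d)$ and $q'(u)=uf'(u)$. Then

$$\frac12\frac d{dt}\int\phi^2u^2+\int\phi^2u\,\Lambda u=\int q(u)\cdot\nabla_x\phi^2 .$$

Writing $\tilde u,\tilde\phi$ for the values at a second point, we have

$$(u-\tilde u)(\phi^2u-\tilde\phi^2\tilde u)=(\phi u-\tilde\phi\tilde u)^2-u\tilde u(\phi-\tilde\phi)^2 .$$

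The integral formula for $\Lambda$ therefore gives

$$\int\phi^2u\,\Lambda u\ge\|\phi u\|_{\dot H^{1/2}}^2-M^2\|\phi\|_{\dot H^{1/2}}^2 .$$

Integrating in time, we get $\phi u\in L^2(0,T';H^{1/2})$ for every $T'<T$ and every $\phi$.

Since $f$ is Lipschitz on $[-M,M]$, the same holds for $\phi f(u)$. If $\phi_1$ is a cutoff equal to $1$ near $\operatorname{supp}\phi$, then $\phi\Lambda u-\phi\Lambda(\phi_1u)$ is bounded. So the equation gives $\partial_t(\phi u)\in L^2(0,T';H^{-1/2})$. By the Lions–Magenes lemma, $\phi u\in C([0,T'];L^2)$. The weak formulation identifies its initial value as $\phi u_0$.

Now let $u_1,u_2$ be two bounded weak solutions with the same datum. For $t>0$, the chain rule and Kato's inequality apply:

$$\partial_t|u_1-u_2|+\operatorname{div}\big[\operatorname{sgn}(u_1-u_2)(f(u_1)-f(u_2))\big]+\Lambda|u_1-u_2|\le0 .$$

Test with $P_1$ and use $|\nabla_xP_1|+|\Lambda P_1|\le CP_1$. This gives

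$$\frac d{dt}\int|u_1-u_2|\,d\mu\le C\int|u_1-u_2|\,d\mu .$$

The integral tends to $0$ as $t\to0$, so $u_1=u_2$. ∎

*Proof of the Corollary.* Smoothness follows from Theorem B and the equation. The energy equality at positive times and the bound $|u|\le M$ give $u\in L^2(0,T;H^{1/2})$.

To include $t=0$, let $u_h$ be a spatial mollification at scale $h$. Then

$$\frac12\frac d{dt}\|u_h\|_{L^2}^2+\|u_h\|_{\dot H^{1/2}}^2=\int\big((uv)_h-u_hv_h\big)\cdot\nabla_xu_h .$$

By the commutator identity of [CET] and the $L^2$ boundedness of $\mathcal T$, the right side is bounded in absolute value by

$$CMh^{-1}\sup_{|\xi|\le h}\|u(t,\cdot+\xi)-u(t)\|_{L^2}^2 .$$

This quantity is at most $CM\|u(t)\|_{\dot H^{1/2}}^2$ and tends to zero for every $t>0$. Integrate from time $0$ and use dominated convergence. ∎

## 7. Unbounded solutions: proof of Theorem C

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Write $\langle\cdot\rangle$ for the spatial mean and $H$ for the Hilbert transform, so that $\Lambda=\partial_xH$.

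An explicit example already shows that Theorem B fails just outside $L^\infty$:

$$u_*(x)=\frac2\pi\operatorname{sgn}(\sin x)\log|\cot(x/2)| .$$

The Hardy-space function $-\frac{2i}{\pi^2}\log^2\frac{1+\zeta}{1-\zeta}$ on the unit disc vanishes at $0$ and has boundary values $u_*+\frac i2(1-u_*^2)$. Hence $u_*^2/2+Hu_*=1/2$. So $u_*$ is a stationary weak solution with only logarithmic singularities.

To prove Theorem C we add oscillations successively, in the spirit of convex integration [DS]. We construct pairs $(u_n,R_n)$, smooth for $t>0$, with $R_n>0$ for $t>0$ and

$$\partial_tu_n+\partial_x\big(u_n^2/2+Hu_n+R_n\big)=0. \tag{7.1}$$

Let $u_1$ be the entropy solution. By the preceding sections it is periodic, smooth on $(0,T]\times\mathbb T$, and belongs to $C([0,T];L^2)$. Let $R_1=Kt$, where $K>0$ is a parameter.

**The step.** Choose $\chi_n\in C_c^\infty((0,T];[0,1])$ equal to $1$ on $[T/n,T]$. With a small absolute constant $c_0$, put

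$$a_n=c_0\,\chi_n\frac{R_n}{1+R_n}.$$

Solve $\phi_t+u_n\phi_x=0$ on $(0,T]$ with $\phi(T,x)=x$. Then $\phi_x>0$ and $\phi-x$ is periodic. For a large integer $N$, define

$$\psi=\frac{a_n\sin N\phi}{N\phi_x},\qquad u_{n+1}=u_n+\psi_x,\qquad R_{n+1}=R_n-\psi_t-u_n\psi_x-\tfrac12\psi_x^2-H\psi_x .$$

This preserves (7.1) and changes nothing outside $\operatorname{supp}\chi_n$.

The transport equation for $\phi$ gives $\psi_t+u_n\psi_x=O(N^{-1})$. For smooth $g$, non-stationary phase shows that the Fourier coefficients of $ge^{iN\phi}$ at frequencies $k\le0$ are $O((N+|k|)^{-j})$ for every $j$. Thus $H\psi_x=a_n\sin N\phi+O(N^{-1})$. We conclude that, uniformly,

$$u_{n+1}=u_n+a_n\cos N\phi+O(N^{-1}),$$

$$R_{n+1}=R_n-a_n\sin N\phi-\tfrac12a_n^2\cos^2N\phi+O(N^{-1}).$$

Since $a_n\le c_0\min(1,R_n)$, and $R_n$ has a positive lower bound on $\operatorname{supp}\chi_n$, positivity is preserved for large $N$.

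As $N\to\infty$, spatial means converge, uniformly in $t$, to the values obtained by first averaging over the phase $\vartheta=N\phi$. For $0\le a\le c_0$,

$$\frac1{2\pi}\int_0^{2\pi}\exp\Big(\pm\frac a4\cos\vartheta-\frac a2\sin\vartheta-\frac{a^2}4\cos^2\vartheta\Big)d\vartheta=1-\frac3{64}a^2+O(a^3)\le1 .$$

We can therefore choose $N$ so that, for all $t\in[0,T]$ and $1\le j\le n$,

$$\big\langle e^{R_{n+1}/2}\cosh(u_{n+1}/4)\big\rangle\le\big\langle e^{R_n/2}\cosh(u_n/4)\big\rangle+2^{-n}, \tag{7.2}$$

$$\langle R_{n+1}\rangle\le\langle R_n\rangle-\tfrac14\langle a_n^2\rangle+2^{-n}, \tag{7.3}$$

$$\big|\langle(u_{n+1}-u_j)^2+2R_{n+1}\rangle-\langle(u_n-u_j)^2+2R_n\rangle\big|\le2^{-n}. \tag{7.4}$$

**Convergence.** By (7.3), $\sum_n\langle a_n^2\rangle<\infty$ for each $t$. For $t\ge T/n$, Cauchy–Schwarz and (7.2) give

$$\langle R_n\rangle^2\le c_0^{-2}\langle a_n^2\rangle\,\langle(1+R_n)^2\rangle\le C\langle a_n^2\rangle .$$

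Also $R_n(0)=0$. Hence $\langle R_n\rangle\to0$ at every time. The continuous functions $\langle R_n\rangle+2^{1-n}$ decrease in $n$, so the convergence is uniform by Dini's theorem.

Summing (7.4) gives $\langle(u_n-u_j)^2\rangle\le2\langle R_j\rangle+2^{1-j}$ for $n\ge j$. Thus $u_n$ converges in $C([0,T];L^2)$ to a limit $u$. By (7.1), $u$ is a weak solution with datum $u_0$. Estimate (7.2) and Fatou's lemma give the exponential bound, and interpolation gives continuity in every $L^q$ with $q<\infty$.

Finally, summing (7.4) with $j=1$ gives

$$\big|\langle(u-u_1)^2\rangle(T)-2KT\big|\le1 .$$

Letting $K\to\infty$ therefore produces infinitely many distinct solutions. ∎

## References

[A] N. Alibaud, *Entropy formulation for fractal conservation laws*, J. Evol. Equ. 7 (2007).

[AA] N. Alibaud, B. Andreianov, *Non-uniqueness of weak solutions for the fractal Burgers equation*, Ann. Inst. H. Poincaré C 27 (2010), 997–1016.

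[AB] D. Albritton, R. Beekie, *Long-time behavior of scalar conservation laws with critical dissipation*, arXiv:2010.09065.

[BSV] T. Buckmaster, S. Shkoller, V. Vicol, *Nonuniqueness of weak solutions to the SQG equation*, Comm. Pure Appl. Math. 72 (2019).

[CC] C. H. Chan, M. Czubak, *Regularity of solutions for the critical N-dimensional Burgers' equation*, arXiv:0810.3055.

[CET] P. Constantin, W. E, E. Titi, *Onsager's conjecture on the energy conservation for solutions of Euler's equation*, Comm. Math. Phys. 165 (1994).

[CV] L. Caffarelli, A. Vasseur, *Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation*, Ann. of Math. 171 (2010).

[CVi] P. Constantin, V. Vicol, *Nonlinear maximum principles for dissipative linear nonlocal operators and applications*, Geom. Funct. Anal. 22 (2012).

[CW] P. Constantin, J. Wu, *Regularity of Hölder continuous solutions of the supercritical quasi-geostrophic equation*, Ann. Inst. H. Poincaré C 25 (2008).

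[DDL] H. Dong, D. Du, D. Li, *Finite time singularities and global well-posedness for fractal Burgers equations*, Indiana Univ. Math. J. 58 (2009).

[DGV] J. Droniou, T. Gallouët, J. Vovelle, *Global solution and smoothing effect for a non-local regularization of a hyperbolic equation*, J. Evol. Equ. 3 (2003).

[DR] G. De Philippis, F. Rindler, *On the structure of 𝒜-free measures and applications*, Ann. of Math. 184 (2016).

[DS] C. De Lellis, L. Székelyhidi, *The Euler equations as a differential inclusion*, Ann. of Math. 170 (2009).

[FS] E. Fabes, D. Stroock, *The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations*, Duke Math. J. 51 (1984).

[GR] L. Gennaioli, F. Rindler, *Concentration phenomena and the Vanishing Mass Conjecture*, arXiv:2608.20899.

[K] V. Kurenok, *Stochastic equations with time-dependent drift driven by Lévy processes*, arXiv:math/0604136.

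[KNS] A. Kiselev, F. Nazarov, R. Shterenberg, *Blow up and regularity for fractal Burgers equation*, Dyn. Partial Differ. Equ. 5 (2008).

[KNV] A. Kiselev, F. Nazarov, A. Volberg, *Global well-posedness for the critical 2D dissipative quasi-geostrophic equation*, Invent. Math. 167 (2007).

[M] F. Marchand, *Weak-strong uniqueness criteria for the critical quasi-geostrophic equation*, Phys. D 237 (2008).

[MW] C. Miao, G. Wu, *Global well-posedness of the critical Burgers equation in critical Besov spaces*, arXiv:0805.3465.

[Si] L. Silvestre, *On the differentiability of the solution to the Hamilton–Jacobi equation with critical fractional diffusion*, Adv. Math. 226 (2011).

[St] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton University Press, 1970.
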